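\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\tr}{tr}

\title{Plane Sections and Radical Sylvester-Gallai Configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the radical Sylvester-Gallai theorem of Oliveira and
Sengupta. Let $\cF$ be a finite set of pairwise non-associate irreducible forms
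of degree at most $d$ over an algebraically closed field $\K$ of characteristic
$0$, such that the radical of the ideal generated by any two members contains a
third member. We show that
\[
\trdeg_\K(\cF)\le 10d^6
\qquad\text{and}\qquad
\dim(\spn_\K\cF)\le\binom{10d^6+d}{d}.
\]
The proof restricts the forms to a generic plane, differentiates the
coefficients of the resulting curves, and counts pairs of curves in two ways.
It needs no induction on the degree, no Ananyan-Hochster theory and no earlier
Sylvester-Gallai theorem. The same argument covers product configurations and
their robust versions.
\end{abstract}

\section{Introduction}

The Sylvester-Gallai (SG) theorem says that a finite set of points in real
space is collinear if the line through any two of them contains a third. Over
$\C$ such a set is coplanar \cite{K86}, and its dimension stays bounded when
only a constant fraction of the pairs is required to have a third point
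\cite{BDWY11,DSW14}. Theorems of this kind underlie identity tests for depth-3
circuits. With depth-4 circuits in view, Gupta \cite{G14} asked for analogues in
which points are replaced by polynomials of bounded degree.

Throughout, $\K$ is an algebraically closed field of characteristic $0$ and
$S=\K[x_1,\dots,x_N]$. Homogeneous polynomials are called \emph{forms}.

\begin{definition}[Radical Sylvester-Gallai configuration]
A set $\cF=\{F_1,\dots,F_m\}\subset S$ of pairwise non-associate irreducible
forms of degree at most $d$ is a \emph{$d$-radical SG configuration} if for all
$i\ne j$ there is $k\ne i,j$ with $F_k\in\rad(F_i,F_j)$.
\end{definition}

Oliveira and Sengupta \cite{OS24} proved that the span of such a configuration
has dimension at most some $\lambda(d)$, independent of $\K$, $N$ and $m$. This
settled \cite[Conjecture 2]{G14}. We give a new proof of their theorem, with an
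explicit $\lambda$.

\begin{theorem}[Radical Sylvester-Gallai Theorem]\label{thm:main}
Every $d$-radical SG configuration $\cF\subset S$ satisfies
\[
\trdeg_\K(\cF)\le 10d^6
\qquad\text{and}\qquad
\dim(\spn_\K\cF)\le\lambda(d):=\binom{10d^6+d}{d}.
\]
\end{theorem}

The proof works unchanged under a weaker hypothesis. Call a pair $i\ne j$
\emph{covered} if $\prod_{k\ne i,j}F_k\in\rad(F_i,F_j)$. In a radical SG
configuration all pairs are covered.

\begin{theorem}[Robust Product Sylvester-Gallai Theorem]\label{thm:robust}
Let $0<\delta\le1$, and let $\cF=\{F_1,\dots,F_m\}\subset S$ consist of pairwise
non-associate irreducible forms of degree at most $d$. Suppose that every $i$
forms a covered pair with at least $\delta(m-1)$ indices $j$. Put
$r=\lfloor 10d^6/\delta\rfloor$. Then $\trdeg_\K(\cF)\le r$ and
$\dim(\spn_\K\cF)\le\binom{r+d}{d}$.
\end{theorem}

\subsection{Main technical result \& overview of the proof}

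Both theorems follow from a rigidity statement about plane curves. The
\emph{leading form} of a polynomial is its homogeneous part of highest degree.

\begin{definition}[Arrangement of curves]
Let $K$ be a subfield of $\C$. A \emph{$(K,d)$-arrangement} is a list of
irreducible polynomials $f_1,\dots,f_m\in\C[s,t]$ of degree at most $d$ whose
leading forms lie in $K[s,t]$ and are pairwise coprime. Write $C_i\subset\C^2$
for the curve $f_i=0$. A pair $i\ne j$ is \emph{covered} if each point of
$C_i\cap C_j$ lies on some $C_k$ with $k\ne i,j$.
\end{definition}

\begin{theorem}[Rigidity of plane curves]\label{thm:planar}
Let $0<\delta\le1$, and let $f_1,\dots,f_m$ be a $(K,d)$-arrangement in which
every $i$ forms a covered pair with at least $\delta(m-1)$ indices $j$. Then the
coefficients of $f_1,\dots,f_m$ generate a field of transcendence degree at most
$10d^6/\delta$ over $K$.
\end{theorem}

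\paragraph{I. From forms to curves.}
We restrict each $F_i$ to a plane through a generic point $\xi$. This gives an
arrangement whose constant terms are the numbers $F_i(\xi)$, so
Theorem~\ref{thm:planar} bounds $\trdeg_\K(\cF)$. For polynomials of bounded
degree, this in turn bounds the linear span.

\paragraph{II. From curves to subspaces.}
The differentials of the coefficients of $f_i$ span a space $V_i$ of dimension
at most $d^2$, however many variables $F_i$ involves. We must bound
$\dim\sum_iV_i$. An intersection point of two curves is algebraic over their
coefficients, whether or not the intersection is transverse. So a transcendental
point lying on three curves forces a linear dependence among their three spaces.
Conversely, if a curve moves while its intersection points with a fixed curve
stay still, then the equation of the fixed curve divides the velocity of the
moving one. This can happen for at most $d-1$ fixed curves. Both observations
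remain valid modulo any subspace $U$.

\paragraph{III. Counting.}
If $\sum_iV_i$ is large, then some nonzero quotient of it has an inner product
in which the $V_i$ are nearly orthogonal on average. Three dependent subspaces
cannot be pairwise nearly orthogonal, and Step II supplies enough dependences
for a contradiction.

\subsection{Related Work}

\paragraph{Non-linear Sylvester-Gallai problems:}
The cases $d=2$ and $d=3$ of Gupta's conjecture are due to Shpilka \cite{S20}
and to Oliveira and Sengupta \cite{OS22}. The general proof in \cite{OS24}
lowers the degree by passing to quotients of $S$ by strong sequences, in the
sense of Ananyan and Hochster \cite{AH20}, and its bound is defined by a nested
recursion. Garg, Oliveira and Sengupta extended that method to product
configurations \cite{GOS25a}, which is the case $\delta=1$ of
Theorem~\ref{thm:robust} with a non-explicit bound, and to colored
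configurations \cite{GOS25b}. Robust radical SG theorems for quadratics appear
in \cite{PS22,GOS22}. We know of no earlier bound on the transcendence degree
that is polynomial in $d$. We do not treat colored configurations, or the
auxiliary theorem over quotient rings that carries the induction in \cite{OS24}.

\paragraph{Scaling and rigidity:}
Step III adapts known ideas. Lemma~\ref{lem:scaling} is a variant of the scaling
theorems of Barthe \cite{B98}, Forster \cite{F02}, and Bennett, Carbery, Christ
and Tao \cite{BCCT08}, and we include a proof. Combining scaling with a trace
inequality is the method of \cite{BDWY11,DSW14}. Dvir and Hu \cite{DH16} applied
scaling to SG configurations of subspaces, factoring out any subspace that
obstructs it, as we also do. The closest relative of Theorem~\ref{thm:planar} is
the theorem of Dvir, Garg, Oliveira and Solymosi \cite{DGOS18} that bounds the
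degrees of freedom of a point set with many collinear triples. That theorem
concerns points and lines, and assumes that the configuration is a nonsingular
point of its realization space. Linearizing algebraic dependence by derivations
is classical \cite{I71}, and the substitution in Lemma~\ref{lem:span} is a
faithful homomorphism in the sense of \cite{BMS13}. The contribution of this
paper lies in Steps I and II, which make these linear tools apply to forms of
any degree.

\subsection{Organization}

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:ag} carries out Step
II, Section~\ref{sec:scaling} contains the linear algebra for Step III, and
Section~\ref{sec:sections} carries out Step I. The theorems are proved in
Section~\ref{sec:main}. Apart from textbook facts, nothing is used without
proof.

\section{Notations and Conventions}\label{sec:notation}

For a subfield $K\subset\C$, let $\Omega=\Omega_{\C/K}$ be the complex vector
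space of K\"ahler differentials, and write $\partial c\in\Omega$ for the
differential of $c\in\C$. We use three standard facts about characteristic $0$
(see \cite[Chapter 16]{E95}).

\begin{enumerate}
\item[(D1)] For any linear functional $\theta$ on $\Omega$, the map
$D=\theta\circ\partial$ is a derivation of $\C$ that vanishes on $K$.
\item[(D2)] We have
$\trdeg_KK(c_1,\dots,c_n)=\dim\spn_\C(\partial c_1,\dots,\partial c_n)$. In
particular, if $c$ is algebraic over $K(c_1,\dots,c_n)$, then $\partial c$ lies
in this span.
\item[(D3)] The kernel of a derivation $D$ of $\C$ is an algebraically closed
subfield. (Apply $D$ to the minimal equation of an element over the kernel.)
\end{enumerate}

A derivation acts on $\C[s,t]$ coefficient by coefficient. For Hermitian
operators, $A\preceq B$ means that $B-A$ is positive semidefinite, and
$A\prec B$ that it is positive definite.

\section{Algebraic geometry}\label{sec:ag}

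\subsection{Curves with fixed intersection points}

\begin{lemma}\label{lem:fixed}
Let $f,g$ be distinct members of a $(K,d)$-arrangement, and let $D$ be a
derivation of $\C$ vanishing on $K$. Suppose that $Dg=0$, and that $D$ kills
both coordinates of every common zero of $f$ and $g$. Then $g$ divides $Df$.
\end{lemma}

\begin{proof}
Let $X$ be the normalization of the projective closure of the curve $g=0$, and
consider the rational function $\phi=(Df)/f$ on $X$. We show that $\phi$ has no
pole.

The leading form of $f$ has coefficients in $K$, so $\deg Df<\deg f$. This
leading form is nonzero at the points at infinity of $g=0$, since it is coprime
to the leading form of $g$. Hence $\phi$ is regular and vanishes at the points
of $X$ at infinity. It is also regular above every affine point where $f\neq0$.

The remaining points of $X$ are the branches of $g=0$ at common zeros $p$ of $f$
and $g$. Both $g$ and $p$ are defined over $K_0=\ker D$, which is algebraically
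closed by (D3). By the Newton-Puiseux theorem over $K_0$, each such branch has a
parametrization $\gamma(u)\in K_0[[u]]^2$. Write
$f(\gamma(u))=\sum_{n\ge e}c_nu^n$ with $c_e\ne0$. As $D$ kills the coefficients
of $\gamma$, we get
\[
(Df)(\gamma(u))=\sum_{n\ge e}(Dc_n)u^n.
\]
So $Df$ vanishes on the branch to at least the order that $f$ does, and $\phi$
is regular there.

A regular function on an irreducible projective curve is constant, and $\phi$
vanishes at infinity. Thus $Df$ vanishes on the curve $g=0$. Since $g$ is
irreducible, it divides $Df$.
\end{proof}

\begin{example}
We cannot conclude that $Df=0$. Take $g=t$ and $f=s^2+t^2+\xi t-1$, with $\xi$
transcendental over $K$ and $D\xi=1$. The common zeros are $(\pm1,0)$, and
$Df=t$.
\end{example}

\subsection{Moving points}

Fix a $(K,d)$-arrangement $f_1,\dots,f_m$. For an index $i$ and a point
$p=(p_1,p_2)\in\C^2$, define subspaces of $\Omega$ by
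\[
V_i=\spn_\C\{\partial c : c\text{ is a coefficient of }f_i\},
\qquad
T_p=\spn_\C\{\partial p_1,\partial p_2\}.
\]
Only the coefficients in degrees below $\deg f_i$ contribute to $V_i$, so
\begin{equation}\label{eq:dim}
\dim V_i\le\binom{d+1}{2}\le d^2.
\end{equation}

\begin{lemma}\label{lem:moving}
Let $U\subset\Omega$ be any subspace, and denote images in $\Omega/U$ by a bar.
Call a point $p$ \emph{moving} if $\ov T_p\ne0$.
\begin{enumerate}
\item If a moving point lies on three distinct curves $C_i,C_j,C_k$, then the
sum $\ov V_i+\ov V_j+\ov V_k$ is not direct.
\item If $\ov V_i\ne0$, then for all but at most $d-1$ indices $j\ne i$, either
$\ov V_i\cap\ov V_j\ne0$ or $C_i\cap C_j$ contains a moving point.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $p$ be the point. The set $C_i\cap C_j$ is finite, so the coordinates of
$p$ are algebraic over the field generated by the coefficients of $f_i$ and
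$f_j$. By (D2), $T_p\subset V_i+V_j$. The same holds for the other two pairs, so
\[
0\ne\ov T_p\subset(\ov V_i+\ov V_j)\cap(\ov V_j+\ov V_k)\cap(\ov V_i+\ov V_k).
\]
For a direct sum this intersection would be zero.

2. Fix a nonzero linear functional $\theta$ on $\ov V_i$. Let $h$ be the
polynomial obtained from $f_i$ by replacing each coefficient $c$ with
$\theta(\ov{\partial c})$. Then $h\ne0$ and $\deg h\le d-1$.

Suppose that $j\ne i$ satisfies neither alternative. Since
$\ov V_i\cap\ov V_j=0$, we can extend $\theta$ to a functional on $\Omega/U$
that vanishes on $\ov V_j$. By (D1) this gives a derivation $D$ with $Df_i=h$
and $Df_j=0$. No point of $C_i\cap C_j$ is moving, so $D$ kills the coordinates
of all these points. By Lemma~\ref{lem:fixed}, $f_j$ divides $h$. The $f_j$ are
irreducible and pairwise non-associate, and $h$ does not depend on $j$. Hence
there are at most $d-1$ such $j$.
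\end{proof}

\section{Scaling of subspaces}\label{sec:scaling}

In this section $V_1,\dots,V_m$ are arbitrary subspaces of a finite-dimensional
complex vector space $V$.

\begin{lemma}[Scaling]\label{lem:scaling}
Let $\mu>0$ satisfy $\sum_i\dim V_i<\mu\dim V$. Then there are a proper subspace
$U\subsetneq V$ and a Hermitian inner product on $V/U$ such that the orthogonal
projections $P_i$ onto the images $\ov V_i\subset V/U$ satisfy
$\sum_iP_i\preceq\mu I$.
\end{lemma}

\begin{proof}
Choose $U$ maximal among the subspaces with
$\sum_i\dim(V_i\cap U)\ge\mu\dim U$. The zero subspace has this property and $V$
does not, so $U$ exists and is proper. For $W\supsetneq U$ we have
$\dim(\ov V_i\cap\ov W)=\dim(V_i\cap W)-\dim(V_i\cap U)$. Using the maximality
of $U$ and replacing $V$ by $V/U$, we may therefore assume that $V=\C^r$ with
$r\geq1$, and that
\begin{equation}\label{eq:sparse}
\sum_i\dim(V_i\cap W)<\mu\dim W\qquad\text{for every subspace }W\ne0.
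\end{equation}
Discard the $V_i$ that are zero, and let the columns of a matrix $B_i$ be a
basis of $V_i$. On the set of Hermitian matrices with $0\prec A\preceq I$,
consider
\[
\Phi(A)=\sum_i\log\det(B_i^*AB_i)-\mu\log\det A .
\]

\emph{The function $\Phi$ attains its infimum.} Take a sequence of matrices
along which $\Phi$ decreases to its infimum. Write each as
$A=Q\,\mathrm{diag}(e^{-a_1},\dots,e^{-a_r})\,Q^*$, with $Q$ unitary and
$a_1\ge\dots\ge a_r\ge a_{r+1}:=0$. After passing to a subsequence, $Q$
converges to a unitary matrix $Q_\infty$. Let $W_j$ be the span of its first $j$
columns, and put $J_i=\{j: V_i\cap W_j\ne V_i\cap W_{j-1}\}$.

For each $j\in J_i$ pick a vector of $V_i\cap W_j$ outside $W_{j-1}$. These
vectors are a basis of $V_i$ in echelon form with respect to the columns of
$Q_\infty$. So the maximal minor of $Q_\infty^*B_i$ with rows $J_i$ is nonzero,
and the same minor of $Q^*B_i$ is eventually bounded away from zero. Keeping
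only this term in the Cauchy-Binet formula gives
\[
\log\det(B_i^*AB_i)\ \ge\ -\sum_{j\in J_i}a_j-O(1)
\]
along the sequence. Since $|J_i\cap\{1,\dots,j\}|=\dim(V_i\cap W_j)$, summation
by parts yields
\[
\Phi(A)\ \ge\ \sum_{j=1}^r(a_j-a_{j+1})
\Big(\mu j-\sum_i\dim(V_i\cap W_j)\Big)-O(1).
\]
By \eqref{eq:sparse}, the $r$ large brackets are positive constants. Thus
$\Phi(A)\ge\varepsilon a_1-O(1)$ for some $\varepsilon>0$, and $a_1$ is bounded.
The sequence therefore stays in a compact set $\{e^{-c}I\preceq A\preceq I\}$,
and $\Phi$ has a minimizer.

\emph{The minimizer gives the inner product.} Let $A$ be a minimizer, and use
the inner product $\langle x,y\rangle=y^*Ax$. Let $v$ be a unit vector for it
and let $0<\tau<1$. The matrix $A-\tau Avv^*A$ is again in the domain of $\Phi$.
Passing to it multiplies $\det A$ by $1-\tau$, and multiplies $\det(B_i^*AB_i)$
by $1-\tau\|P_iv\|^2$. By minimality,
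\[
\sum_i\log\big(1-\tau\|P_iv\|^2\big)-\mu\log(1-\tau)\ge0.
\]
Dividing by $\tau$ and letting $\tau\to0$, we obtain $\sum_i\|P_iv\|^2\le\mu$.
\end{proof}

\begin{lemma}[Dependent subspaces are correlated]\label{lem:angles}
Give $V$ a Hermitian inner product, let $P_i$ be the orthogonal projection onto
$V_i$, and put $w_{ij}=\tr(P_iP_j)$.
\begin{enumerate}
\item We have $w_{ij}\ge0$. If $V_i\cap V_j\ne0$, then $w_{ij}\ge1$.
\item Let $E$ be a set of at least three indices such that $V_i+V_j+V_k$ is not
direct for any distinct $i,j,k\in E$. Then the average of $w_{ij}$ over distinct
$i,j\in E$ is at least $1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The number $w_{ij}$ is the sum of $|\langle x,y\rangle|^2$ as $x$ and $y$ run
over orthonormal bases of $V_i$ and $V_j$. Hence $w_{ij}\geq 0$, and
$w_{ij}\ge|\langle x,y\rangle|^2$ for any unit vectors $x\in V_i$ and
$y\in V_j$.

2. By averaging over triples, it is enough to prove
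$w_{ij}+w_{jk}+w_{ik}\ge3/4$. Take $x\in V_i$, $y\in V_j$, $z\in V_k$, not all
zero, with $x+y+z=0$. If one of them is zero, part 1 applies to the other two
spaces. Otherwise the Gram matrix $G$ of the three normalized vectors has trace
$3$ and rank at most $2$. Therefore
$9/2\le\tr(G^2)\le3+2(w_{ij}+w_{jk}+w_{ik})$.
\end{proof}

\section{General plane sections}\label{sec:sections}

\subsection{Restricting a configuration to a plane}

\begin{proposition}\label{prop:section}
Let $\cF=\{F_1,\dots,F_m\}\subset S$, with $m\ge2$, consist of pairwise
non-associate irreducible forms of degree at most $d$. There are a subfield
$K\subset\C$ and a $(K,d)$-arrangement $f_1,\dots,f_m$ such that:
\begin{enumerate}
\item every pair that is covered in $\cF$ is covered in the arrangement;
\item the constant terms of the $f_i$ generate a field of transcendence degree
at least $\trdeg_\K(\cF)$ over $K$.
\end{enumerate}
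\end{proposition}

\begin{proof}
The form $\prod_iF_i$ is square-free, so a general line meets its projective
hypersurface transversally (Bertini's theorem). Thus there are $a,b\in\K^N$ such
that $\prod_iF_i(sa+tb)$ is a nonzero square-free binary form. For each covered
pair, fix an identity $(\prod_{k\ne i,j}F_k)^e=GF_i+HF_j$ in $S$.

Let $K\subset\K$ be a countable algebraically closed subfield containing the
coordinates of $a$ and $b$, the coefficients of the $F_i$, and the coefficients
in these identities. Embed $K$ in $\C$, choose $\xi\in\C^N$ with coordinates
algebraically independent over $K$, and define
\[
f_i(s,t)=F_i(\xi+sa+tb).
\]
The leading form of $f_i$ is $F_i(sa+tb)$. These leading forms lie in $K[s,t]$,
are square-free, and are pairwise coprime. Substituting $x=\xi+sa+tb$ into the
fixed identities proves (1). The constant term of $f_i$ is $F_i(\xi)$, and forms
that are algebraically independent over $\K$ are so over $K$. This proves (2).

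It remains to check that $f_i$ is irreducible over $\C$. The substitution
$x\mapsto x+sa+tb$ is an automorphism of $K[x,s,t]$, so $F_i(x+sa+tb)$ is
irreducible in that ring. By Gauss's lemma, $f_i$ is irreducible over
$L=K(\xi)$. Let $h$ be an irreducible factor of $f_i$ over the algebraic closure
$\ov L\subset\C$. The leading form of $f_i$ splits into linear factors over $K$,
so we can scale $h$ to have its leading form in $K[s,t]$.

For $\sigma\in\mathrm{Gal}(\ov L/L)$, the polynomial $\sigma h$ is then an
irreducible factor of $f_i$ with the same leading form as $h$. If
$\sigma h\ne h$, the two are non-associate, so $h\cdot\sigma h$ divides $f_i$.
This is impossible because the leading form of $f_i$ is square-free. Hence
$h\in L[s,t]$, and $h$ is a scalar multiple of $f_i$. So $f_i$ is irreducible
over the algebraically closed field $\ov L$, and therefore over $\C$.
\end{proof}

\subsection{From transcendence degree to linear span}

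\begin{lemma}\label{lem:span}
Let $\cF\subset S$ be a finite set of polynomials of degree at most $d$, and let
$r=\trdeg_\K(\cF)$. Then $\dim(\spn_\K\cF)\le\binom{r+d}{d}$.
\end{lemma}

\begin{proof}
Let $F_1,\dots,F_r\in\cF$ be algebraically independent. By the Jacobian
criterion, we may reorder the variables so that
$\det(\partial F_i/\partial x_j)_{i,j\le r}\ne0$. Substitute constants for
$x_{r+1},\dots,x_N$ so that this determinant stays nonzero, and let
$\pi:\K[\cF]\to\K[x_1,\dots,x_r]$ be the resulting homomorphism. By the Jacobian
criterion again, $\pi$ is injective on $R=\K[F_1,\dots,F_r]$.

Every nonzero $G\in\K[\cF]$ is algebraic over $R$. The constant term of an
equation of least degree for $G$ over $R$ is a nonzero element of $R$ that is a
multiple of $G$ in $\K[\cF]$. Hence $\pi(G)\ne0$. So $\pi$ embeds $\spn_\K\cF$
in the space of polynomials of degree at most $d$ in $r$ variables.
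\end{proof}

\section{Main Result}\label{sec:main}

\subsection{Proof of the rigidity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Let $V_i\subset\Omega$ be the spaces of Section~\ref{sec:ag}, and let
$V=\sum_iV_i$. By (D2), we must show that $\dim V\le10d^6/\delta$. Suppose not.
By \eqref{eq:dim} we have $\dim V\le d^2m$, so
\begin{equation}\label{eq:large}
\delta m>10d^4.
\end{equation}
Put $\mu=\delta m/(10d^4)$. Then $\sum_i\dim V_i\le d^2m<\mu\dim V$.
Lemma~\ref{lem:scaling} gives a subspace $U\subsetneq V$ and an inner product on
$V/U$ for which $M=\sum_iP_i\preceq\mu I$. Let $n$ be the number of indices with
$\ov V_i\ne0$. Since $U\ne V$, we have $n\ge1$. Set $w_{ij}=\tr(P_iP_j)$ and
$w=\sum_{i\ne j}w_{ij}$, where pairs are ordered from now on. Then
\begin{equation}\label{eq:upper}
w\le\tr(M^2)\le\mu\tr M\le\mu d^2n.
\end{equation}

Let $\mathcal A$ be the set of pairs $i\neq j$ with $\ov V_i\cap\ov V_j\ne0$.
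Let $\mathcal B$ be the set of covered pairs for which $C_i\cap C_j$ contains a
point that is moving with respect to $U$. Applying Lemma~\ref{lem:moving}(2) to
each $i$ with $\ov V_i\ne0$, we get
\begin{equation}\label{eq:lower}
|\mathcal A|+|\mathcal B|\ \ge\ n\big(\delta(m-1)-(d-1)\big)\ \ge\ n(\delta m-d).
\end{equation}

By Lemma~\ref{lem:angles}(1), $|\mathcal A|\le w$. To bound $|\mathcal B|$, let
$p$ run over the moving points that lie on at least three curves, and put
$E_p=\{i:p\in C_i\}$. Every pair in $\mathcal B$ is contained in some $E_p$. By
Lemma~\ref{lem:moving}(1), each $E_p$ satisfies the hypothesis of
Lemma~\ref{lem:angles}(2) for the spaces $\ov V_i$. By B\'ezout's theorem, a
pair is contained in at most $d^2$ of the sets $E_p$. Therefore
\[
|\mathcal B|\ \le\ \sum_p|E_p|\,(|E_p|-1)
\ \le\ 4\sum_p\ \sum_{\substack{i,j\in E_p\\ i\ne j}}w_{ij}\ \le\ 4d^2w.
\]
Combining these bounds with \eqref{eq:upper} and \eqref{eq:lower} gives
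\[
n(\delta m-d)\ \le\ 5d^2w\ \le\ 5d^4\mu n\ =\ n\,\delta m/2.
\]
Hence $\delta m\le2d$, which contradicts \eqref{eq:large}.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
We may assume $m\ge2$. The arrangement given by Proposition~\ref{prop:section}
satisfies the hypothesis of Theorem~\ref{thm:planar}. Its constant terms are
among its coefficients, so $\trdeg_\K(\cF)\le10d^6/\delta$.
Lemma~\ref{lem:span} now bounds the span.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $F_k\in\rad(F_i,F_j)$ for some $k\ne i,j$, then the pair $i,j$ is covered. So
Theorem~\ref{thm:robust} applies with $\delta=1$. The function
$\lambda(d)=\binom{10d^6+d}{d}$ is increasing and does not depend on $\K$, $N$
or $m$.
\end{proof}

\end{document}
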